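\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\PP}{\mathbf{P}^1}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\disc}{\mathbb{D}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Minkowski content of self-affine sets]{Dimension maximizing measures and the Minkowski content of planar self-affine sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a strongly separated planar self-affine set whose linear parts are strongly irreducible and proximal. Its box dimension is known to be the affinity dimension $s_0$. We prove that the area of its $r$-neighbourhood, divided by $r^{2-s_0}$, always converges, and that the limit is positive if and only if $s_0\neq1$. In that case the normalized area on the neighbourhoods converges to a measure comparable to the dimension maximizing Gibbs measure (K\"aenm\"aki measure). For $s_0<1$ this measure is also comparable to the packing measure.
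\end{abstract}

\maketitle

\section{Introduction and Statements}

Fix $N\geq2$ invertible real $2\times2$ matrices $\mathcal{A}=(A_1,\dots,A_N)$ of norm less than one, and affine maps $f_i(x)=A_ix+t_i$. The iterated function system $\Phi=\{f_i\}_{i=1}^N$ determines a \emph{self-affine set} $\Lambda$, the non-empty compact solution of $\Lambda=\bigcup_if_i(\Lambda)$. The \emph{strong separation condition} (SSC) asks that this union be disjoint. For $X\subset\R^2$ we write $X_r$ for the closed $r$-neighbourhood of $X$, and $\Leb_d$ denotes Lebesgue measure on $\R^d$.

Let $\alpha_1(A)\geq\alpha_2(A)$ be the singular values of $A$, and set
$$
\phi^s(A):=\begin{cases}\alpha_1(A)^s & 0\leq s\leq1,\\ \alpha_1(A)\alpha_2(A)^{s-1} & 1<s\leq2.\end{cases}
$$
For a word $w=i_1\dots i_n$ let $A_w=A_{i_1}\cdots A_{i_n}$. Under the SSC the equation
$$
\lim_{n\to\infty}\frac1n\log\sum_{|w|=n}\phi^s(A_w)=0
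$$
has a unique solution $s_0\in(0,2)$, the \emph{affinity dimension}. Falconer~\cite{F88} showed that $\overline{\dim}_B\Lambda\leq s_0$.

The tuple $\mathcal{A}$ is \emph{strongly irreducible} if it preserves no non-empty finite set of lines. It is \emph{proximal} if some $A_w$ is hyperbolic, that is, has two eigenvalues of different moduli. By Feng and K\"aenm\"aki~\cite{FK}, irreducibility gives a unique ergodic shift-invariant measure $\mu$ on $\Sigma=\{1,\dots,N\}^{\mathbb{N}}$ such that
\begin{equation}\label{eGibbs}
C^{-1}\phi^{s_0}(A_w)\leq\mu[w]\leq C\phi^{s_0}(A_w)\quad\text{for every word }w.
\end{equation}
Its image $\nu^K$ under the coding map $\pi\colon\Sigma\to\Lambda$ is the \emph{K\"aenm\"aki measure}, see~\cite{K}.

B\'ar\'any and Rams~\cite[Theorem~1.1]{BR} proved that
\begin{equation}\label{edim}
\dim_H\nu^K=\dim_H\Lambda=\dim_B\Lambda=s_0
\end{equation}
for almost every tuple in an explicit region of matrices with entries of constant sign, and for all translations satisfying the SSC. B\'ar\'any, Hochman and Rapaport~\cite{BHR} obtained the last two equalities for every strongly irreducible proximal tuple. They remarked that their method gives the first one when the matrices preserve a multicone. Hochman and Rapaport~\cite{HR} relaxed the separation condition. Recently Li, Pan and Zhang~\cite{LPZ} treated Zariski dense linear parts in every dimension, and B\'ar\'any, K\"aenm\"aki and Kolossv\'ary~\cite{BKK} computed the dimension of all projections onto lines.

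All these results determine exponents. In particular, they give $\Leb_2(\Lambda_r)=r^{2-s_0+o(1)}$. For separated self-similar sets much more is known. In the non-lattice case they are \emph{Minkowski measurable}, meaning that $r^{s_0-2}\Leb_2(\Lambda_r)$ has a positive and finite limit; see Lalley~\cite{L}, Falconer~\cite{F95}, Gatzouras~\cite{G}, and Winter~\cite{W} for the local version. For strongly irreducible proximal systems we know of no general result that even gives the order of magnitude of $\Leb_2(\Lambda_r)$. Hausdorff measure cannot provide it, since $\mathcal{H}^{s_0}(\Lambda)$ may vanish, see B\'ar\'any, K\"aenm\"aki and Yu~\cite{BKY}. Our main result decides Minkowski measurability for all these systems and identifies the K\"aenm\"aki measure geometrically.

Call two measures \emph{comparable} if each is at most a constant multiple of the other. Let $\mathcal{P}^s$ denote packing measure.

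\begin{theorem}\label{tmain}
Suppose that $\mathcal{A}$ is strongly irreducible and proximal, and that $\Phi$ satisfies the SSC. Then \eqref{edim} holds, and the following are true.
\begin{enumerate}[(i)]
\item\label{c1} The limit $\mathcal{M}(\Lambda):=\lim_{r\to0}r^{s_0-2}\Leb_2(\Lambda_r)$ exists and is finite. It is positive if and only if $s_0\neq1$.
\item\label{c2} If $s_0\neq1$, then $r^{s_0-2}\Leb_2|_{\Lambda_r}$ converges weakly to a measure comparable to $\nu^K$.
\item\label{c3} If $s_0<1$, then $\mathcal{P}^{s_0}|_\Lambda$ is comparable to $\nu^K$, and so $0<\mathcal{P}^{s_0}(\Lambda)<\infty$. If $s_0=1$, then $\mathcal{H}^1(\Lambda)=0$.
\end{enumerate}
\end{theorem}

Tuples of matrices with entries of constant sign are proximal, and they are strongly irreducible outside a proper algebraic set. Hence Theorem~\ref{tmain} contains \cite[Theorem~1.1]{BR}. Unlike the self-similar case, no arithmetic assumption is needed. Our contribution is \eqref{c1}--\eqref{c3}. The proof of \eqref{edim} is included because it follows quickly from a proposition that we need anyway. We do not treat overlapping or higher dimensional systems.

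The existence of $\mathcal{M}(\Lambda)$ comes from renewal theory for matrix products, as developed by Kesten~\cite{Ke} and by Guivarc'h and Le Page~\cite{GL}. The main work is to decide whether the limit vanishes, and this is a question about projections. For $s_0<1$ we show that the projections of distinct cylinders have, on average, exponentially small overlap. For $s_0>1$ we show that all projections of $\Lambda$ have positive length. A property of this kind is a hypothesis in Falconer~\cite{F92}, and singular self-affine measures with all projections absolutely continuous were constructed by Algom, Rodriguez Hertz and Wang~\cite{ARW}. For $s_0=1$ we show that typical projections have zero length.

\subsection*{Structure of the paper} Section~\ref{sp} sets up a Markov chain of directions. Section~\ref{sover} is about overlaps of projections and Section~\ref{slength} is about their length. The renewal theorem is proved in Section~\ref{sren}, and Section~\ref{sproof} combines these results.

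\section{Preliminaries}\label{sp}

From now on the assumptions of Theorem~\ref{tmain} are in force and $s=s_0$. The letters $c,C$ denote positive constants whose values may change. They depend on $\Phi$ and on parameters that have already been fixed. We write $a\asymp b$ if $ca\leq b\leq Ca$. Logarithms have base $2$. Let $g>0$ be the least distance between two of the sets $f_i(\Lambda)$. For $\omega\in\Sigma$ put $\omega|n=\omega_0\dots\omega_{n-1}$.

Let $\DD_n$ be the partition of $\R$ into dyadic intervals of length $2^{-n}$, and let $[a]_n\in\DD_n$ be the interval containing $a$. We write $H_n$ for the entropy of a measure or of a random variable with respect to $\DD_n$. A \emph{Laplace variable} is one with density $\frac12e^{-|z|}$.

Points of the projective line $\PP$ are represented by unit vectors, and $\xi(\theta)=(\cos\theta,\sin\theta)$. For $\xi\neq0$ put
$$
E(\xi):=\{\ip{\xi}{x}:x\in\Lambda\},\qquad\xi_w:=A_w^*\xi/|A_w^*\xi|.
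$$
To treat all values of $s$ together, define
$$
(\beta,d_i,\tA_i):=\begin{cases}(s,\,1,\,A_i)&\text{if }s\leq1,\\(2-s,\,|\det A_i|,\,A_i/|\det A_i|)&\text{if }s>1.\end{cases}
$$
Then $0<\beta\leq1$ and, extending $d_i$ and $\tA_i$ multiplicatively to words,
\begin{equation}\label{ephi}
\phi^s(A_w)=d_w\|\tA_w\|^\beta=|\det A_w|^{s/2}\bigl(\alpha_1(A_w)/\alpha_2(A_w)\bigr)^{\beta/2}.
\end{equation}
The next three lemmas belong to the theory of~\cite{GL}. We include the proofs, which are short in the plane.

\begin{lemma}\label{lgap}
There is $c>0$ such that $\mu\{\omega:\alpha_2(A_{\omega|n})\geq2^{-cn}\alpha_1(A_{\omega|n})\}\leq C2^{-cn}$.
\end{lemma}

\begin{proof}
By \eqref{eGibbs} and \eqref{ephi}, it suffices to show that $\sum_i|\det A_i|^{s/2}<1$. The same formulas show that the sum is at most $1$. If it were $1$, the Bernoulli measure with weights $|\det A_i|^{s/2}$ would be at most $C\mu$, and hence equal to $\mu$. Then $\alpha_1(A_w)/\alpha_2(A_w)$ would be bounded, contrary to proximality.
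\end{proof}

Thus the Lyapunov exponents $\chi_j=-\lim\frac1n\log\alpha_j(A_{\omega|n})$ of $\mu$ satisfy $0<\chi_1<\chi_2$. By \eqref{eGibbs}, the entropy of $\mu$ is
\begin{equation}\label{eent}
h_\mu=s\chi_1\ \text{ if }s\leq1,\qquad h_\mu=\chi_1+(s-1)\chi_2\ \text{ if }s>1.
\end{equation}

\begin{lemma}\label{lpsi}
There is a probability measure $\lambda$ on $\PP$ such that the function $\Psi(M):=\int|Mv|^\beta d\lambda(v)$ on $2\times2$ matrices satisfies
$$
\Psi(M)\asymp\|M\|^\beta\quad\text{and}\quad\Psi(M)=\sum_id_i\Psi(M\tA_i).
$$
\end{lemma}

\begin{proof}
The Schauder--Tychonoff theorem gives $\lambda$ and $a>0$ such that $\sum_id_i\int\varphi(\tA_iv)\,d\lambda=a\int\varphi\,d\lambda$ for every continuous, even, $\beta$-homogeneous $\varphi$. The support of $\lambda$ is invariant, so it is not a single point. By compactness $\Psi(M)\asymp\|M\|^\beta$. Finally $a^n=\sum_{|w|=n}d_w\Psi(\tA_w)\asymp1$, so $a=1$.
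\end{proof}

For $M\neq0$ define a measure $Q_M$ and a probability measure $P_M$ on $\Sigma$ by
$$
Q_M[w]:=d_w\Psi(M\tA_w),\qquad P_M:=Q_M/\Psi(M).
$$
Since $|\Psi(M)-\Psi(M')|\leq\|M-M'\|^\beta$, we have
\begin{equation}\label{eQ}
P_M\leq C\mu,\qquad Q_{\Id}\asymp\mu,\qquad|Q_M-Q_{M'}|\leq C\|M-M'\|^\beta\mu.
\end{equation}
A word with $\|MA_w\|\leq\varepsilon\|M\|\|A_w\|$ has $P_M[w]\leq C\varepsilon^\beta\mu[w]$. Summing over the minimal such words gives
\begin{equation}\label{ecancel}
P_M\bigl\{\omega:\|MA_{\omega|n}\|\leq\varepsilon\|M\|\|A_{\omega|n}\|\text{ for some }n\bigr\}\leq C\varepsilon^\beta.
\end{equation}

Under $P_M$ the matrices $M_n=M\tA_{\omega|n}$ form a Markov chain, in which every letter has transition probability at least $c$. Denote its transition operator by $P$. It induces a chain on the compact space $\St$ of matrices of norm one, taken modulo left multiplication by orthogonal matrices.

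We identify a vector $\xi$ with the matrix $x\mapsto(\ip{\xi}{x},0)$. This defines $\Psi(\xi)$, $Q_\xi$ and $P_\xi$, and it identifies $\PP$ with the set of rank one elements of $\St$. On $\PP$ the chain moves from $\xi$ to $\xi_w$ with probability $P_\xi[w]$.

\begin{lemma}\label{lstat}
The chain on $\St$ has a unique stationary measure $\eta$, and $\eta(\PP)=1$. In the two-sided stationary chain $(\xi_n,\omega_n)_{n\in\mathbb{Z}}$ the letters are distributed according to $\mu$. Almost surely, $\xi_0$ is the limit of the directions most expanded by $W_n=A_{\omega_{-n}}\cdots A_{\omega_{-1}}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lgap} and \eqref{ecancel}, $|\det M_n|/\|M_n\|^2\to0$ in probability. So every stationary measure $\eta$ is carried by $\PP$. The measure $\int P_\xi\,d\eta$ is shift-invariant and at most $C\mu$, hence equal to $\mu$. The direction $\xi_0$ is that of $W_n^*\xi_{-n}$. Its angle with the direction most expanded by $W_n$ is at most $C\alpha_2(W_n)/|W_n^*\xi_{-n}|$, which again tends to $0$ in probability. The most expanded directions converge by Oseledets' theorem. So $\xi_0$ is their limit, and this determines $\eta$.
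\end{proof}

By uniqueness, the stationary chain is ergodic and
\begin{equation}\label{ecesaro}
\frac1n\sum_{k<n}P^k\varphi\to\int\varphi\,d\eta\quad\text{uniformly, for every }\varphi\in C(\St).
\end{equation}
Let $\widetilde\eta$ be the periodic lift of $\eta$ to $\R$ under $\theta\mapsto\xi(\theta)$. Let $\vartheta$ be the probability measure proportional to $e^{-|\theta|}d\widetilde\eta(\theta)$. Its image in $\PP$ is comparable to $\eta$.

\begin{lemma}\label{lperf}
The measure $\eta$ has no atoms. Moreover, there is $\varepsilon_0\in(0,1)$ with the following property. Let $0<r\leq1$, and let $e^{V}d\widetilde\eta$ be a probability measure, where $V$ is $(4/r)$-Lipschitz. Then this measure gives mass at most $1/4$ to every interval of radius $\varepsilon_0r$.
\end{lemma}

\begin{proof}
Both claims follow by iteration once we find $\varepsilon,c>0$ such that
\begin{equation}\label{eperf}
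(1+c)\,\eta(B(\xi,\varepsilon r))\leq\eta(B(\xi,r))\quad\text{for all }\xi\in\PP,\ 0<r\leq1.
\end{equation}
The support of $\eta$ is invariant and hence infinite. So there is $c_0\in(0,1)$ such that the complement of any three arcs of length $c_0$ has measure at least $c_0$.

Put $I=B(\xi,\varepsilon r)$ and $J=\PP\setminus B(\xi,r)$. Let $I_n$ and $J_n$ be their preimages under $W_n^*$. Invariance of the cross-ratio gives $\sin|I_n|\sin|J_n|\leq C\varepsilon$. Stop at the first $n$ with $|J_n|\leq c_0$. Each step changes lengths by a bounded factor, so at that time $|J_n|\geq c_0/C$. As $I_n$ and $J_n$ are disjoint, it follows that $|I_n|\leq c_0$ if $\varepsilon$ is small.

Given that we stop with the word $w=\omega_{-n}\dots\omega_{-1}$, the direction $\xi_{-n}$ has density $\zeta\mapsto P_\zeta[w]/\mu[w]$ with respect to $\eta$. This density is at least $c$ outside one arc of length $c_0$. So with conditional probability at least $c$ we have $\xi_{-n}\notin I_n\cup J_n$, that is, $\xi_0\in B(\xi,r)\setminus I$. On the event $\xi_0\in I$ we stop almost surely, because there $|J_n|\to0$ by Lemmas~\ref{lgap} and~\ref{lstat}. This proves \eqref{eperf}.
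\end{proof}

Since $\eta$ has no atoms, there is $c_*>0$ such that
\begin{equation}\label{ehalf}
\eta\{\xi:|\ip{\xi}{u}|\geq c_*\}\geq1/2\quad\text{for every unit vector }u.
\end{equation}
If $u$ is the direction of the major axis of the image of the unit disc $\disc$ under $M$, then these $\xi$ satisfy $|M^*\xi|\geq c_*\|M\|$.

For a unit vector $\xi$, let $m_\xi$ be the law of $\ip{\xi}{\pi\omega}$ under $P_\xi$. Let $\WW(\xi,r)$ be the set of minimal words with $|A_w^*\xi|\leq r$. For $r\leq1$ these words satisfy $|A_w^*\xi|\asymp r$. The Markov property gives
\begin{equation}\label{eself}
m_\xi=\sum_{w\in\WW(\xi,r)}P_\xi[w]\,m_{\xi,w},
\end{equation}
where $m_{\xi,w}$ is the image of $m_{\xi_w}$ under $a\mapsto|A_w^*\xi|a+\ip{\xi}{f_w(0)}$.

By Lemma~\ref{lstat}, the conditional law of the future letters given the past ones is $P_{\xi_0}$, and $\xi_0^\perp$ is the strongly contracted Oseledets direction. Let $h'$ be the conditional entropy of $\omega_0$ given the past and $\ip{\xi_0}{\pi\omega}$. Under the SSC, Feng's Ledrappier--Young formula \cite[Theorems~1.2--1.4]{Fe} reads as follows. The measure $\nu^K$ is exact dimensional, so is $m_\xi$ for $\eta$-a.e.\ $\xi$, and
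\begin{equation}\label{eLY}
\dim_Hm_\xi=\frac{h_\mu-h'}{\chi_1},\qquad\dim_H\nu^K=\frac{h_\mu-h'}{\chi_1}+\frac{h'}{\chi_2}.
\end{equation}

\section{Overlaps of projections}\label{sover}

For a real random variable $\theta$ and a random element $X$, let $K(\theta|X)$ be the expected relative entropy, with respect to $\vartheta$, of the conditional law of $\theta$ given $X$. It equals the mutual information $I(\theta;X)$ plus the relative entropy of the law of $\theta$ with respect to $\vartheta$.

The next proposition concerns a random line through two distant points, each of which is almost independent of the direction of the line. Turning the line slightly about one point and back about the other translates it. Hence the position of the line must be almost uniformly distributed. The idea that two product structures force translation invariance is familiar from the high entropy method of Einsiedler and Katok~\cite{EK}.

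\begin{prop}\label{pkey}
For every $\gamma>0$ there is $\varepsilon>0$ such that the following holds for all large $n$. Let $(\theta,x,y)$ be a random element of $\R\times\Lambda\times\Lambda$ with
$$
|x-y|\geq g,\quad|\ip{\xi(\theta)}{x-y}|\leq2^{2-n},\quad K(\theta|x)\leq\varepsilon n,\quad K(\theta|y)\leq\varepsilon n.
$$
Then $a=\ip{\xi(\theta)}{x}$ satisfies $H_n(a\,|\,\theta)\geq(1-\gamma)n$.
\end{prop}

\begin{proof}
We choose a large integer $R$, then a large integer $m$, and then a small $\varepsilon$. In this proof the constants depend on $\Phi$ only.

Let $h$ be $\ip{\xi'(\theta)}{x-y}$ rounded to a multiple of $2^{-m}$. Then $|h|\asymp1$ and $H(h)\leq m+C$. So $K(\theta|x,h)$ and $K(\theta|y,h)$ are at most $2\varepsilon n$ for large $n$. Let $Z_1,Z_2,\dots$ be Laplace variables, independent of each other and of $(\theta,x,y)$. Put $\Theta_k=\theta+2^{-k}Z_k$ and $\FF_k=(\Theta_1,\dots,\Theta_k)$.

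Let $\varrho_k$ be the conditional law that $\Theta_{k+m}$ would have, given $\FF_k$, if $\theta$ had law $\vartheta$. It is a convolution, one factor of which is proportional to $\exp(-\sum_{i\leq k}2^i|\theta-\Theta_i|)\,d\vartheta(\theta)$. By Lemma~\ref{lperf},
\begin{equation}\label{erho}
\varrho_k(B(z,\varepsilon_02^{-k}))\leq1/4\quad\text{for every }z.
\end{equation}

\emph{Step 1: approximate independence.} Let $K_k$ be the expected relative entropy of the law of $\FF_k$ given $(x,h)$, with respect to the law of $\FF_k$ when $\theta\sim\vartheta$. By data processing, $K_k$ is non-decreasing and at most $2\varepsilon n$. Thus $\sum_k(K_{k+m}-K_k)\leq2m\varepsilon n$. Now apply the chain rule and Pinsker's inequality. On average over $m\leq k\leq n-m$, the expected total variation distance between $\varrho_k$ and the law of $\Theta_{k+m}$ given $(\FF_k,x,h)$ is at most $C\sqrt{m\varepsilon}$. The same holds with $y$ in place of $x$.

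\emph{Step 2: approximate invariance.} Fix $m\leq k\leq n-m$. Let $W$ be uniform on $[0,2^{-k}]$ and independent of everything else. Put
$$
U=\ip{\xi(\Theta_k)}{x}+W,\qquad V=\ip{\xi(\Theta_k)}{y}+W.
$$
Taylor's formula gives
$$
\E\,|V-U-(\Theta_{k+m}-\Theta_k)h|\leq C(2^{-n}+2^{-k-m}+4^{-k})\leq C2^{-k-m}.
$$
Because of the term $W$, the laws of $V$ and of $U+(\Theta_{k+m}-\Theta_k)h$, given all variables except $W$, have expected total variation distance at most $C2^{-m}$.

Let $p$ and $q$ be the densities of $U$ and $V$ given $(\FF_k,h)$. By Step~1, given $(\FF_k,h)$, the laws of $(U,\Theta_{k+m})$ and $(V,\Theta_{k+m})$ are close to $p\times\varrho_k$ and $q\times\varrho_k$. Hence there is a function $b_k>0$ of $(\FF_k,h)$ with three properties: the average of $\E b_k$ over $k$ is at most $C(\sqrt{m\varepsilon}+2^{-m})$; the law of $\Theta_{k+m}$ given $(\FF_k,h)$ is within $b_k$ of $\varrho_k$; and
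\begin{equation}\label{eshift}
\int\bigl\|q-p(\,\cdot-(z-\Theta_k)h)\bigr\|_1\,d\varrho_k(z)\leq b_k.
\end{equation}
Note that $\E|\Theta_{k+m}-\Theta_k|\leq2^{1-k}$. So we can choose $m$ and $\varepsilon$ such that the event
\begin{equation}\label{egood}
b_k\leq4^{-R}\quad\text{and}\quad\varrho_k(B(\Theta_k,R2^{-k}))\geq4/5
\end{equation}
has probability at least $1-C/R$ on average over $k$.

On this event, consider the points $z\in B(\Theta_k,R2^{-k})$ at which the integrand in \eqref{eshift} is at most $2b_k$. They have $\varrho_k$-measure greater than $1/4$. By \eqref{erho}, two of them are more than $\varepsilon_02^{-k}$ apart. We obtain a number $\sigma$ with
$$
c2^{-k}\leq\sigma\leq CR2^{-k}\quad\text{and}\quad\|p-p(\cdot-\sigma)\|_1\leq4^{1-R}.
$$

\emph{Step 3: entropy.} Let $J=\lceil2^{R-k}/\sigma\rceil$, and let $\overline p$ be the average of $p(\cdot-j\sigma)$ over $0\leq j<J$. Then $\|p-\overline p\|_1\leq C2^{-R}$. The density $\overline p$ is a mixture of uniform measures on arithmetic progressions with $J$ terms and step $\sigma$. For each of these, the conditional entropy of $\DD_k$ given $\DD_{k-R}$ is at least $\log J-C\geq R-C\log R$. By concavity the same bound holds for $\overline p$. Passing from $\overline p$ to $p$ changes this conditional entropy by at most $R\|p-\overline p\|_1+C$. Therefore, on average over $k$,
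$$
H\bigl([U]_k\,\big|\,[U]_{k-R},\FF_k,h\bigr)\geq R-C\log R.
$$
An integer-valued variable with bounded first moment has bounded entropy. Since $\E|U-a|\leq C2^{-k}$, we may replace $U$ by $a$ above, and also $H([a]_k\,|\,x,\FF_k)\leq C$. Put $I_k=I(x;[a]_k,\FF_k\,|\,h)$, which is non-decreasing in $k$. On average over $k$,
$$
I_k-I_{k-R}\geq I\bigl(x;[a]_k\,\big|\,[a]_{k-R},\FF_k,h\bigr)\geq R-C\log R.
$$
Summing over $k$ gives $RI_n\geq(n-2m)(R-C\log R)$. On the other hand,
$$
I_n\leq I(x;\theta,[a]_n\,|\,h)\leq2\varepsilon n+H_n(a\,|\,\theta).
$$
This proves the claim if $R$ is large and $\varepsilon$ is small.
\end{proof}

\begin{prop}\label{pdim}
We have $\dim_Hm_\xi=\min\{1,s\}$ for $\eta$-a.e.\ $\xi$, and \eqref{edim} holds.
\end{prop}

\begin{proof}
If $h'=0$, then \eqref{eLY} gives $\dim_H\nu^K=\dim_Hm_\xi=h_\mu/\chi_1\leq1$. By \eqref{eent} this number is $s$.

Let $h'>0$. Then there are $i\neq j$ such that the images of $P_{\xi(\theta)}|_{[i]}$ and $P_{\xi(\theta)}|_{[j]}$ under $\omega\mapsto\ip{\xi(\theta)}{\pi\omega}$ are not mutually singular, for a set of $\theta$ of positive $\vartheta$-measure. Let $\lambda_\theta$ be the minimum of these two images. Draw $(\theta,a)$ with law proportional to $d\lambda_\theta(a)\,d\vartheta(\theta)$. Then draw $x\in f_i(\Lambda)$ and $y\in f_j(\Lambda)$ from the conditional measures of the two restrictions on the fibre over $a$.

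The laws of $(\theta,x)$ and $(\theta,y)$ are at most $C\vartheta\times\nu^K$. So $K(\theta|x)$ and $K(\theta|y)$ are finite, and Proposition~\ref{pkey} gives $H_n(a|\theta)/n\to1$. As $\lambda_\theta\leq m_{\xi(\theta)}$, exact dimensionality gives $(h_\mu-h')/\chi_1=1$. By \eqref{eent} and \eqref{eLY}, $s>1$ and $\dim_H\nu^K=s$.

In both cases \eqref{edim} follows from $\overline{\dim}_B\Lambda\leq s$.
\end{proof}

We measure the overlap at scale $2^{-n}$ by
$$
O_n(\xi):=2^n\Leb_1\bigl\{a:\operatorname{dist}(a,\ip{\xi}{f_i(\Lambda)})\leq2^{-n}\text{ for at least two }i\bigr\}.
$$

\begin{prop}\label{pover}
If $s<1$, then $\int O_n\,d\eta\leq C2^{(s-c)n}$ for all $n\geq0$.
\end{prop}

\begin{proof}
By \eqref{eGibbs} there are at most $C2^{sn}$ minimal words with $\|A_w\|\leq2^{-n}$. So every $f_i(\Lambda)$ contains a $2^{-n}$-dense set of at most $C2^{sn}$ points, and $O_n\leq C2^{sn}$.

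Suppose that $\int O_n\,d\eta\geq2^{(s-\varepsilon)n}$. Then the set of $\theta$ with $O_n(\xi(\theta))\geq2^{(s-\varepsilon)n-1}$ has $\vartheta$-measure at least $c2^{-\varepsilon n}$. Draw $\theta$ from $\vartheta$ conditioned on this set, and draw $a'$ uniformly from the set defining $O_n(\xi(\theta))$. Choose $x$ and $y$ from two different dense sets above, with projections within $2^{1-n}$ of $a'$.

Given $\theta$, every value of $x$ has probability at most $4/O_n(\xi(\theta))$. So $H(x|\theta)\geq(s-\varepsilon)n-3$, while $H(x)\leq sn+C$. Hence $K(\theta|x)\leq2\varepsilon n+C$, and the same holds for $y$. But $H_n(\ip{\xi(\theta)}{x}\,|\,\theta)\leq sn+C$. For small $\varepsilon$ and large $n$, this contradicts Proposition~\ref{pkey} with $\gamma=(1-s)/2$.
\end{proof}

\section{Length of projections}\label{slength}

\subsection{The case $s>1$}

\begin{prop}\label{pac}
If $s>1$, then $\Leb_1(E(\xi))\geq c$ for every unit vector $\xi$, and $\xi\mapsto\mathbf{1}_{E(\xi)}$ is a continuous map into $L^1(\R)$.
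\end{prop}

As in Shmerkin~\cite{Sh}, we combine full dimension with Fourier decay. We need two lemmas. The first is a form of the continuity of $L^q$ dimensions at $q=1$, due for self-similar measures to Shmerkin and Solomyak~\cite{SS}. Its proof uses entropy averages in the manner of Hochman and Shmerkin~\cite{HS}.

\begin{lemma}\label{lld}
Let $s>1$ and $\varepsilon>0$. There are $c,C>0$ such that for every unit vector $\xi$ and all $0<\rho\leq r\leq1$,
$$
m_\xi\{a:m_\xi(B(a,r))>\rho^{-\varepsilon}r\}\leq C\rho^c.
$$
\end{lemma}

\begin{proof}
We first show that $H_n(m_\xi)/n\to1$ uniformly in $\xi$. The measure $m_\xi$ is weakly continuous in $\xi$. Averaging over translates of $\DD_l$ therefore gives a continuous function $b_l\geq0$ on $\PP$ with $|b_l(\xi)-(l-H_l(m_\xi))|\leq C$, uniformly in $l$. By Proposition~\ref{pdim}, $\int b_l\,d\eta=o(l)$. Concavity of conditional entropy and \eqref{eself} give
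$$
H_{j+l}(m_\xi)-H_j(m_\xi)\geq l-C-\sum_{w\in\WW(\xi,2^{-j})}P_\xi[w]\,b_l(\xi_w).
$$
Sum over $j<n$. Every word occurs a bounded number of times and has length at most $Cn$. By \eqref{ecesaro},
$$
\liminf_{n\to\infty}\,\inf_\xi\frac{H_n(m_\xi)}{n}\geq1-\frac Cl\Bigl(1+\int b_l\,d\eta\Bigr),
$$
and the right-hand side tends to $1$ as $l\to\infty$.

Write $S_n(m)=\sum_{I\in\DD_n}m(I)^q$, and fix a large $l$. For $w\in\WW(\xi,2^{-n})$, the measure $m_{\xi,w}$ charges at most $C2^l$ intervals of $\DD_{n+l}$, and $H_{n+l}(m_{\xi,w})\geq(1-\varepsilon/4)l$. R\'enyi entropy converges to Shannon entropy uniformly on a finite simplex. So for some $q>1$ all these measures satisfy
$$
S_{n+l}(m_{\xi,w})\leq\kappa:=2^{-(q-1)(1-\varepsilon/3)l}.
$$
Group the terms of \eqref{eself} by the interval $I\in\DD_n$ that contains $\ip{\xi}{f_w(0)}$. This gives $m_\xi=\sum_Ia_Im^I$, where $m^I$ is a probability measure carried by the $C2^{-n}$-neighbourhood of $I$. By convexity $S_{n+l}(m^I)\leq\kappa$. The neighbourhoods have bounded overlap, so two applications of H\"older's inequality give
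$$
S_{n+l}(m_\xi)\leq C^{q-1}\kappa\sum_Ia_I^q\leq C^{2(q-1)}\kappa\,S_n(m_\xi),
$$
with $C$ independent of $l$ and $q$. If $l$ is large enough, it follows that $S_n(m_\xi)\leq C2^{-(q-1)(1-\varepsilon/2)n}$. Hence $\int m_\xi(B(a,r))^{q-1}dm_\xi(a)\leq Cr^{(q-1)(1-\varepsilon/2)}$, and Markov's inequality finishes the proof.
\end{proof}

The second lemma is an instance of $L^2$ flattening, see Rossi and Shmerkin~\cite{RS} and Khalil~\cite{Kh}. We need it uniformly for local pieces of $\vartheta$, and we give a direct proof.

\begin{lemma}\label{lflat}
For every $\gamma\in(0,1)$ there are $c,C>0$ with the following property. Let $0<\rho\leq1$, $\theta_0\in\R$ and $R\geq1$. Let $\theta_0+\rho X$ have law proportional to $e^{-|\theta-\theta_0|/\rho}d\vartheta(\theta)$, and suppose that $\E|X|\leq R^\gamma$. Then the set
$$
\{t\in[-R,R]:|\E e^{itX}|\geq R^{-c}\}
$$
can be covered by $CR^{3\gamma}$ unit intervals.
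\end{lemma}

\begin{proof}
Let $S=X_1+\dots+X_j$ be a sum of independent copies of $X$, and put $q(r)=\sup_a\Prob(|S-a|\leq r)$. For $r\leq1$ let $Y_i=X_i+rZ_i$, with independent Laplace variables $Z_i$. Given $(Y_i)$, the $X_i$ are independent, and by Lemma~\ref{lperf} each of them lies in any interval of radius $\varepsilon_0r$ with probability at most $1/4$. For such variables the Kolmogorov--Rogozin inequality \cite[Chapter~III]{P} states that $\Prob(|S-a|\leq r\,|\,(Y_i))\leq C_0j^{-1/2}$, where $C_0$ depends on $\varepsilon_0$ only.

The event $|\sum Z_i|\leq2\sqrt j$ is independent of $S$ and has probability at least $1/2$. Together with $|S-a|\leq r$ it implies $|\sum Y_i-a|\leq3\sqrt j\,r$, an event of probability at most $q(3\sqrt j\,r)$. Therefore
$$
q(r)\leq2C_0j^{-1/2}q(3\sqrt j\,r).
$$
Fix $j$ large in terms of $\gamma$. Iteration gives $q(r)\leq Cr^{1-\gamma}$, and so
$$
\int_{-2R}^{2R}|\E e^{itX}|^{2j}dt\leq CR\,q(1/R)\leq CR^\gamma.
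$$
The function $\E e^{itX}$ is $R^\gamma$-Lipschitz. Around every point of the set in the statement, its modulus is thus at least $R^{-c}/2$ on an interval of length $R^{-c-\gamma}$. So a $1$-separated subset of that set has at most $CR^{2\gamma+(2j+1)c}$ points. Take $c=\gamma/(2j+1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pac}]
Fix an even Schwartz function $\varphi$ whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put $\varphi_\delta=\delta^{-1}\varphi(\cdot/\delta)$, $\psi_\delta=\varphi_{\delta/2}-\varphi_\delta$ and
$$
b(\xi,\delta):=\|\psi_\delta*m_\xi\|_1\leq C.
$$
The frequencies $\zeta$ of $\psi_\delta$ satisfy $1/\delta\leq|\zeta|\leq4/\delta$. Moving the mass of a probability measure by distances at most $d$ changes its convolution with $\psi_\delta$ by at most $Cd/\delta$ in $L^1$. In Steps 1--3 we assume that $\delta$ is small.

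\emph{Step 1: truncation.} Put $\rho=\delta^{2/3}$ and fix $\xi=\xi(\theta_0)$. Let $k$ be the largest integer such that $\alpha_2(A_v)\geq\rho^{1/4}$ for all words $v$ of length $k$. The sets $f_v(\Lambda)$ with $|v|=k$ are $g\rho^{1/4}$-separated. As $k\asymp\log(1/\rho)$, there is $c_1\in(0,1)$, depending on $\Phi$ only, such that
$$
\frac{P_\xi[v]}{|A_v^*\xi|}\asymp\Bigl(\frac{|\det A_v|}{|A_v^*\xi|}\Bigr)^{s-1}\leq\|A_v\|^{s-1}\leq\rho^{2c_1}.
$$
Let $0<\varepsilon<c_1$ and $\rho'=(1+\operatorname{diam}\Lambda)\rho$. Let $T(\omega,r)$ be the set of $\omega'$ with $|\ip{\xi}{\pi\omega'-\pi\omega}|\leq r$. Call $\omega$ \emph{good} if its prefixes $u\in\WW(\xi,\rho)$ and $v=\omega|k$ satisfy
\begin{gather*}
\|A_u\|\leq\rho^{3/4},\qquad P_\xi([u]\cap T(\omega,\delta))\leq\rho^{-\varepsilon}P_\xi[u]\,\delta/\rho,\\
P_\xi(T(\omega,\rho'))\leq\rho^{1-\varepsilon},\qquad P_\xi([v]\cap T(\omega,\rho'))\leq\rho^{1+c_1}.
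\end{gather*}
We use \eqref{ecancel} for the first condition, and Lemma~\ref{lld}, applied to $m_{\xi_u}$, $m_\xi$ and $m_{\xi_v}$, for the other three. It follows that the sequences which are not good have $P_\xi$-measure at most $C\rho^c$, where $c$ and $C$ depend on $\varepsilon$.

Retain the words $u\in\WW(\xi,\rho)$ whose cylinder contains a good sequence, and let $x_u\in f_u(\Lambda)$ be coded by one such sequence. Put $h_u=\ip{\xi'(\theta_0)}{x_u}$. Let $Y_u$ be the convolution of $\psi_\delta$ with the image, under $\omega\mapsto\ip{\xi}{\pi\omega}$, of $P_\xi$ restricted to the good part of $[u]$. By the second condition,
\begin{equation}\label{eY}
\|Y_u\|_2^2\leq\|Y_u\|_\infty\|Y_u\|_1\leq C\rho^{-1-\varepsilon}P_\xi[u]^2.
\end{equation}
Divide the retained words into at most $C/\rho$ \emph{columns} $J$, according to the interval of length $\rho$ that contains $\ip{\xi}{x_u}$. Within a column, words whose $h_u$ lie in an interval $I$ of length $\rho^{1/2}$ have the same prefix $v$. So the last two conditions give
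\begin{equation}\label{ecol}
P_J:=\sum_{u\in J}P_\xi[u]\leq\rho^{1-\varepsilon},\qquad\sum_{u\in J,\ h_u\in I}P_\xi[u]\leq\rho^{1+c_1}.
\end{equation}
For $\tau\in\R$ put $Y_{J,\tau}=\sum_{u\in J}Y_u(\cdot-\tau h_u)$. For $x\in f_u(\Lambda)$ we have
$$
\ip{\xi(\theta_0+\tau)}{x}=\ip{\xi}{x}+\tau h_u+O(|\tau|\rho^{3/4}+\tau^2).
$$
Together with \eqref{eQ} this gives
\begin{equation}\label{eerr}
b(\xi(\theta_0+\tau),\delta)\leq\sum_J\|Y_{J,\tau}\|_1+C\Bigl(\rho^c+|\tau|^\beta+\frac{|\tau|\rho^{3/4}+\tau^2}{\delta}\Bigr).
\end{equation}

\emph{Step 2: averaging over the direction.} Let $\theta\sim\vartheta$ and $\theta_0=\theta-\tau$, where $\tau/\rho$ is a Laplace variable independent of $\theta$. The expectation of the error term in \eqref{eerr} is at most $C\rho^c$. Write $\E_0$ for expectation given $\theta_0$.

Apply Lemma~\ref{lflat} to $X=\tau/\rho$ given $\theta_0$, with $\gamma=c_1/3$ and $R=4\rho^{-1/2}\operatorname{diam}\Lambda$. The values of $\theta_0$ with $\E_0|X|>R^\gamma$ have probability at most $R^{-\gamma}$, and we discard them. Let $\zeta$ be a frequency of $\psi_\delta$. For fixed $u$, the number $t=\rho\zeta(h_u-h_{u'})$ lies in $[-R,R]$, and a unit interval of values of $t$ confines $h_{u'}$ to an interval of length $\rho^{1/2}$. So by \eqref{ecol},
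$$
\sum_{u'\in J}P_\xi[u']\,\bigl|\E_0e^{i\tau\zeta(h_u-h_{u'})}\bigr|\leq C\rho^{3c_2}\rho^{1-\varepsilon}+C\rho^{-c_1/2}\rho^{1+c_1},
$$
where $c_2\in(0,c_1/4)$ does not depend on $\varepsilon$. Take $\varepsilon=c_2$, so that the right-hand side is at most $C\rho^{1+2c_2}$. Plancherel's theorem, the Schur test with weights $P_\xi[u]$, and \eqref{eY} give
$$
\E_0\|Y_{J,\tau}\|_2^2\leq C\rho^{1+2c_2}\sum_{u\in J}\frac{\|Y_u\|_2^2}{P_\xi[u]}\leq C\rho^{c_2}P_J.
$$
Outside an interval of length $C(\rho+|\tau|)$, the $L^1$ norm of $Y_{J,\tau}$ is at most $CP_J\delta/\rho$. Also $\sum_JP_J^{1/2}\leq C\rho^{-1/2}$. By the Cauchy--Schwarz inequality,
$$
\E_0\sum_J\|Y_{J,\tau}\|_1\leq C\rho^{c_2/2}(1+\E_0|X|)^{1/2}+C\delta/\rho.
$$
Since $\E|X|=1$, integration over $\theta_0$ yields
\begin{equation}\label{eavg}
\int b(\xi,\delta)\,d\eta(\xi)\leq C\delta^c.
\end{equation}

\emph{Step 3: all directions.} Let $0<\gamma\leq1/2$, and let $\overline b(\xi)$ be the supremum of $b(\xi,\delta')$ over $\delta^\gamma\leq\delta'\leq C\delta^\gamma$. By \eqref{eself},
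\begin{equation}\label{eall}
b(\xi,\delta)\leq\sum_{w\in\WW(\xi,\delta^{1-\gamma})}P_\xi[w]\,\overline b(\xi_w).
\end{equation}
All these $\psi_{\delta'}$ are unchanged by convolution with one sum of boundedly many $\psi_{2^{-j}}$, where $2^{-j}\asymp\delta^\gamma$. So \eqref{eavg} gives $\int\overline b\,d\eta\leq C\delta^{c\gamma}$. Changing the direction by an angle $d$ changes $\overline b$ by at most $C(\delta^{-\gamma}d+d^\beta)$.

The words in \eqref{eall} have length comparable to $\log(1/\delta)$. By Lemma~\ref{lgap} and \eqref{ecancel}, there is $c_3\in(0,1)$, independent of $\gamma$, such that
$$
\alpha_2(A_w)\leq\delta^{2c_3}\|A_w\|\quad\text{and}\quad|A_w^*\xi|\geq\delta^{c_3}\|A_w\|,
$$
except for words of total $P_\xi$-measure $C\delta^c$. Let $w$ be non-exceptional, and let $\widetilde\xi$ be a unit vector with $|A_w^*\widetilde\xi|\geq c_*\|A_w\|$. Then $P_\xi[w]\leq CP_{\widetilde\xi}[w]$, and the angle between $\xi_w$ and $\widetilde\xi_w$ is at most $C\delta^{c_3}$. Take $\gamma=c_3/2$ and average over $\widetilde\xi$, using \eqref{ehalf}. By stationarity,
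$$
b(\xi,\delta)\leq C\delta^c+C\sum_{n\leq C\log(1/\delta)}\int P^n\overline b\,d\eta\leq C\delta^{c'}
$$
for some $c'>0$ and every $\xi$.

\emph{Step 4: conclusion.} The series $m_\xi=\varphi*m_\xi+\sum_{j\geq0}\psi_{2^{-j}}*m_\xi$ converges in $L^1$, uniformly in $\xi$. So $m_\xi$ has a density $p_\xi$ that is $L^1$-continuous in $\xi$. The function $\Leb_1\{p_\xi>0\}$ is positive and lower semicontinuous, hence at least $c$.

Next we argue as in Mauldin and Simon~\cite{MS}. By \eqref{eself}, the set $\{p_\xi>0\}$ has measure at least $cr$ in $B(a,r)$, for every $a\in E(\xi)$ and small $r$. By the density theorem, $p_\xi>0$ almost everywhere on $E(\xi)$. Now let $\widetilde\xi\to\xi$. Since $p_{\widetilde\xi}$ vanishes outside $E(\widetilde\xi)$, we get $\Leb_1(E(\xi)\setminus E(\widetilde\xi))\to0$. Finally, $\Leb_1(E(\widetilde\xi)\setminus E(\xi))\to0$ by compactness.
\end{proof}

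\subsection{The case $s=1$}

\begin{prop}\label{pcrit}
If $s=1$, then $\Leb_1(E(\xi))=0$ for every $\xi$.
\end{prop}

\begin{proof}
The function $\ell(\xi)=\Leb_1(E(\xi))/\Psi(\xi)$ on $\PP$ is upper semicontinuous, and $\ell\leq P\ell$. By \eqref{ecesaro}, $\ell\leq\ell_0:=\int\ell\,d\eta$ everywhere. So $\ell=\ell_0$ almost everywhere, and by semicontinuity on the whole of $S=\operatorname{supp}\eta$.

Assume that $\ell_0>0$, and let the direction of $\xi$ lie in $S$. Since $S$ is invariant, the \emph{tile} $\ip{\xi}{f_w(\Lambda)}$ has length $\ell_0Q_\xi[w]$. Over the words of any given length these numbers add up to $\Leb_1(E(\xi))$. So tiles of the same generation are disjoint up to null sets. Consequently, almost every point of $E(\xi)$ has a unique preimage in $\Lambda$, and
\begin{equation}\label{etile}
\Leb_1|_{E(\xi)}\text{ is the image of }\ell_0Q_\xi\text{ under }\omega\mapsto\ip{\xi}{\pi\omega}.
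\end{equation}

Choose $\xi^\circ=\xi(\theta_0)\in S$ such that $S$ accumulates at $\xi^\circ$ from both sides, and such that the image $\nu_0$ of $\nu^K$ under $x\mapsto\ip{\xi^\circ}{x}$ has no atoms. This is possible because $S$ is uncountable and each condition excludes only countably many directions. For the second one, note that a non-atomic measure charges at most countably many lines.

We claim that $E(\xi^\circ)$ contains an interval. By ergodicity there are $\xi\in S$ and $\omega\in\Sigma$ such that $a=\ip{\xi}{\pi\omega}$ is a density point of $E(\xi)$, and $\xi_{\omega|n}\to\pm\xi^\circ$ along a subsequence. Put $r=|A_{\omega|n}^*\xi|$, and rescale the tiles of $\WW(\xi,r)$ by $z\mapsto(z-a)/r$. They become essentially disjoint sets $z_j+E(\zeta_j)$, with $|\zeta_j|\asymp1$ and with directions in $S$. A bounded number of them meet $[-1,1]$. Pass to a subsequence along which these $z_j$ and $\zeta_j$ converge, and call the limit tiles $T_j$.

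By \eqref{etile} and \eqref{eQ}, Lebesgue measure on each tile converges weakly to Lebesgue measure on the limit tile. Hence $\sum_j\mathbf{1}_{T_j}=1$ almost everywhere on $(-1,1)$. The limit $T_0$ of the tiles of $\omega|n$ is a translate of $\pm E(\xi^\circ)$ containing $0$. By \eqref{etile} it has positive measure in $(-1,1)$, so some point of $T_0\cap(-1,1)$ lies in no other $T_j$. The tiles are closed, so $T_0$ contains a neighbourhood of that point. This proves the claim.

Let $I\subset E(\xi^\circ)$ be an open interval. For almost every $a\in I$ let $x(a)\in\Lambda$ be its preimage, and put $h(a)=\ip{\xi'(\theta_0)}{x(a)}$. Let $\varphi\geq0$ be smooth with compact support in $I$, and let $\xi=\xi(\theta_0+\tau)\in S$. By \eqref{etile},
$$
\int\varphi(\ip{\xi}{\pi\omega})\,dQ_\xi\leq\frac1{\ell_0}\int\varphi\,d\Leb_1=\int\varphi(\ip{\xi^\circ}{\pi\omega})\,dQ_{\xi^\circ}.
$$
Expand the left-hand side, using \eqref{eQ} with $\beta=1$. We get
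$$
\tau\int\varphi'h\,d\Leb_1\leq C|\tau|\int\varphi\,d\nu_0+O_\varphi(\tau^2),
$$
with $C$ independent of $\varphi$. Letting $\tau\to0$ from both sides gives $|\int\varphi'h\,d\Leb_1|\leq C\int\varphi\,d\nu_0$. So the distributional derivative of $h$ is a measure without atoms, and $h$ agrees almost everywhere with a continuous function. Since $\Lambda$ is closed, it contains the graph of this function in the basis $\xi(\theta_0),\xi'(\theta_0)$. But $\Lambda$ is totally disconnected by the SSC. Hence $\ell_0=0$.
\end{proof}

\section{A renewal theorem}\label{sren}

For $M\neq0$ put $t(M)=\log\|M\|$ if $s\leq1$, and $t(M)=-\log\|M\|$ if $s>1$. The map $M\mapsto(M/\|M\|,t(M))$ identifies the non-zero matrices, modulo left multiplication by orthogonal matrices, with $\St\times\R$. At every step of the chain, $t$ decreases by an amount $\sigma\in[c,C]$. Let $\overline\sigma$ be the mean of $\sigma$ in the stationary chain, and put $U=\sum_{n\geq0}P^n$.

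The following is a version of Kesten's theorem \cite{Ke,GL} with a matrix as the starting point. We use the standard Choquet--Deny argument, together with a result of Guivarc'h and Urban~\cite{GU}: in a strongly irreducible proximal subsemigroup of $GL_2(\R)$, the logarithms of the spectral radii of the hyperbolic elements generate a dense subgroup of $\R$.

\begin{prop}\label{pren}
Let $\varphi$ be a bounded Borel function on $\St\times\R$ with compact support, which is continuous at every point of $\PP\times\R$. Then
$$
U\varphi(M)\to\frac1{\overline\sigma}\iint\varphi(\xi,t)\,d\eta(\xi)\,dt\quad\text{as }t(M)\to\infty.
$$
\end{prop}

\begin{proof}
By the portmanteau theorem we may assume that $\varphi$ is continuous. Every path visits the support of $\varphi$ a bounded number of times, so $U\varphi$ is bounded. It is also uniformly continuous. Indeed, let $\|M-M'\|\leq\varepsilon\|M\|$. Then $P_M$ and $P_{M'}$ are $C\varepsilon^\beta$-close in total variation by \eqref{eQ}. By \eqref{ecancel}, outside an event of probability $C\varepsilon^{\beta/2}$ we have $\|M_n-M_n'\|\leq\sqrt\varepsilon\|M_n\|$ for all $n$.

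So every sequence $t_j\to\infty$ has a subsequence along which $U\varphi(\cdot,\cdot+t_j)$ converges locally uniformly. The limit $H$ is bounded and uniformly continuous, and $PH=H$. We show that $H$ is constant.

Let $B=\tA_w$ be hyperbolic, with spectral radius $\varrho$ and dominant unit eigenvector $u$. The function $H_1(M)=H(\varrho M)-H(M)$ is also bounded and satisfies $PH_1=H_1$. So $H(M_n)$ and $H_1(M_n)$ are bounded martingales, and their increments over any fixed number of steps are square summable in mean. Every word $v$ has conditional probability at least $c^{|v|}$ at every time. Therefore, almost surely and for every $v$,
\begin{equation}\label{emart}
H(M_n\tA_v)-H(M_n)\to0,\qquad H_1(M_n\tA_v)-H_1(M_n)\to0.
\end{equation}
By irreducibility, for each $n$ there is a word $v$ of length at most one with $|M_n\tA_vu|\geq c\|M_n\|$. Then $X=M_n\tA_vB^k$ satisfies $\|XB\mp\varrho X\|\leq\varepsilon_k\|X\|$, where $\varepsilon_k\to0$ does not depend on $n$. By uniform continuity, $H_1(X)$ is close to $H(XB)-H(X)$. Letting $n\to\infty$ and then $k\to\infty$, we see from \eqref{emart} that $H_1(M_n)\to0$ almost surely. Hence $H_1=0$.

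By the result of Guivarc'h and Urban, $H$ does not depend on $t$. By \eqref{ecesaro} it is constant. To find its value, integrate $\varphi=U\varphi-PU\varphi$ over $\PP\times(-\infty,t_j]$. By stationarity, for large $j$,
$$
\iint\varphi\,d\eta\,dt=\E\int_{t_j-\sigma}^{t_j}U\varphi(\xi_1,t)\,dt,
$$
where $(\xi_1,\sigma)$ is the first step of the stationary chain. The right-hand side tends to $\overline\sigma H$.
\end{proof}

\section{Proof of Theorem~\ref{tmain}}\label{sproof}

The equalities \eqref{edim} were obtained in Proposition~\ref{pdim}. For the rest, let $\operatorname{adj}M$ be the adjugate of $M$, and define
$$
F(M):=\begin{cases}\Leb_2(M\Lambda+\disc)&\text{if }s\leq1,\\ \Leb_2(\Lambda+(\operatorname{adj}M)\disc)&\text{if }s>1,\end{cases}\qquad G:=F/\Psi.
$$
These are locally bounded functions on $\St\times\R$. For a word $u$, put $M_{u,r}=\tA_u/r$ if $s\leq1$ and $M_{u,r}=r\tA_u$ if $s>1$. Then $t(M_{u,r})\to\infty$ as $r\to0$, and a change of variables gives
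\begin{equation}\label{evol}
r^{s-2}\Leb_2\bigl((f_u\Lambda)_r\bigr)=Q_{\Id}[u]\,G(M_{u,r}).
\end{equation}
Replacing $\Lambda$ by $f_i(\Lambda)$ in the definition of $F(M)$ gives $d_iF(M\tA_i)$. Hence
$$
D(M):=\sum_id_iF(M\tA_i)-F(M)\geq0.
$$

\begin{lemma}\label{lcont}
The function $F$ is continuous at every matrix of rank one.
\end{lemma}

\begin{proof}
For $s\leq1$ this holds because the points at distance exactly $1$ from a compact set form a null set.

Let $s>1$. Upper semicontinuity follows from compactness. An ellipse contains its major axis, so it remains to show that $\Leb_2(\Lambda+I)$ is lower semicontinuous in the segment $I=[-l,l]\xi^\perp$. Use the coordinates given by $\xi$ and $\xi^\perp$. For $|w|=k$, let $b_w$ be the second coordinate of a fixed point of $f_w(\Lambda)$, and let $\delta_k=\max_{|w|=k}\operatorname{diam}f_w(\Lambda)$. For large $k$, the set
$$
\bigcup_{|w|=k}\ip{\xi}{f_w(\Lambda)}\times[b_w-l+\delta_k,\,b_w+l-\delta_k]
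$$
lies between $\Lambda+(1-2\delta_k/l)I$ and $\Lambda+I$. Its area therefore tends to $\Leb_2(\Lambda+I)$ from below as $k\to\infty$. For fixed $k$, this area is continuous in $(\xi,l)$ by Proposition~\ref{pac}.
\end{proof}

\begin{lemma}\label{ldef}
If $s<1$, then for all large $L$ and all $r>0$,
$$
\sum_{w:\ \|A_w\|\geq2^Lr}D(A_w/r)\leq C2^{-cL}r^{-s}.
$$
\end{lemma}

\begin{proof}
The number $D(M)$ is at most $N$ times the area of the set of points that lie in two or more of the sets $Mf_i(\Lambda)+\disc$. This set is empty if $\alpha_2(M)>2/g$. Otherwise it lies in a strip of bounded width, parallel to the direction $u$ of the major axis of $M\disc$. Let $|\ip{\xi}{u}|\geq c_*$ and $n=\lfloor\log|M^*\xi|\rfloor$. Projecting the set onto $\xi$, we get
$$
D(M)\leq C\,O_n(M^*\xi/|M^*\xi|).
$$
Apply this to $M=A_w/r$, for which $P_\xi[w]\asymp(2^nr)^s$, and average over $\xi$ using \eqref{ehalf}. In terms of the stationary chain, the sum in the statement is at most
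$$
Cr^{-s}\sum_{n\geq L-C}2^{-sn}\sum_{k\geq0}\E\bigl[O_n(\xi_k)\,\mathbf{1}\{2^nr\leq|A_{\omega|k}^*\xi_0|<2^{n+1}r\}\bigr].
$$
Shift time by $k$ in the $k$th term. The indicator then says that the sum of the $k$ decrements $\sigma$ preceding time $0$ lies in a given unit interval. This happens for at most $C$ values of $k$. So the inner sum is at most $C\int O_n\,d\eta$, and Proposition~\ref{pover} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tmain}]
For large $L$ let $\kappa(t)=\min\{1,\max\{0,t-L\}\}$, and put
$$
\varphi_L:=\kappa\,PG-P(\kappa G).
$$
This function is bounded and has compact support, and by Lemma~\ref{lcont} it satisfies the assumptions of Proposition~\ref{pren}. Since $PG-G=D/\Psi$, we have $\kappa G-P(\kappa G)=\varphi_L-\kappa D/\Psi$. Every path eventually leaves the support of $\kappa$, so
\begin{equation}\label{eren}
G(M)=U\varphi_L(M)-U(\kappa D/\Psi)(M)\quad\text{whenever }t(M)\geq L+1.
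\end{equation}
As $t(M)\to\infty$, the first term on the right tends to
$$
J(L):=\frac1{\overline\sigma}\,\E\int G(\xi_1,t)\bigl(\kappa(t+\sigma)-\kappa(t)\bigr)\,dt.
$$
The weight $\kappa(t+\sigma)-\kappa(t)$ is non-negative and has integral $\sigma\asymp1$. Thus
\begin{equation}\label{eJ}
c\int\inf_{|t-L|\leq C}G(\xi,t)\,d\eta(\xi)\leq J(L)\leq C\int\sup_{|t-L|\leq C}G(\xi,t)\,d\eta(\xi).
\end{equation}
For $s\leq1$ we also have
\begin{equation}\label{erank}
G(\xi,t)\asymp2^{(1-s)t}\Leb_1\bigl(E(\xi)+[-2^{-t},2^{-t}]\bigr).
\end{equation}
We claim that $G(M_{u,r})$ tends, as $r\to0$, to a finite number $\mathfrak{m}$ independent of $u$, and that $\mathfrak{m}>0$ exactly when $s\neq1$.

\emph{The case $s>1$.} By the SSC, $D(M)=0$ if $\|M\|<g/2$. So for large $L$ the last term of \eqref{eren} vanishes, and $\mathfrak{m}=J(L)$. By Proposition~\ref{pac}, $F(M)\geq c\|M\|$ for $M$ of rank one. Hence $\mathfrak{m}>0$ by \eqref{eJ}.

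\emph{The case $s=1$.} Since $D\geq0$, we have $\limsup_{r\to0}G(M_{u,r})\leq J(L)$. By \eqref{eJ}, \eqref{erank} and Proposition~\ref{pcrit}, $J(L)\to0$ as $L\to\infty$. Hence $\mathfrak{m}=0$.

\emph{The case $s<1$.} By Lemma~\ref{ldef},
$$
0\leq U(\kappa D/\Psi)(M_{u,r})\leq\frac1{\Psi(A_u/r)}\sum_{w:\ \|A_w\|\geq2^Lr}D(A_w/r)\leq C_u2^{-cL}.
$$
So all limit points of $G(M_{u,r})$ lie in $[J(L)-C_u2^{-cL},J(L)]$. As $L$ is arbitrary, the limit exists and equals $\mathfrak{m}=\lim_{L\to\infty}J(L)$. Moreover $\mathfrak{m}\geq J(L)-C2^{-cL}$. By Proposition~\ref{pdim}, $\dim_HE(\xi)\geq s$ for $\eta$-a.e.\ $\xi$. Then \eqref{eJ} and \eqref{erank} show that, for every $\varepsilon>0$, we have $J(L)\geq2^{-\varepsilon L}$ for all large $L$. Hence $\mathfrak{m}>0$.

The claim and \eqref{evol}, applied to the empty word, give \eqref{c1}. For fixed $k$ and small $r$, the set $\Lambda_r$ is the disjoint union of the sets $(f_u\Lambda)_r$ with $|u|=k$. So $r^{s-2}\Leb_2|_{\Lambda_r}$ converges weakly to $\mathfrak{m}\,\pi_*Q_{\Id}$. By \eqref{eQ} this gives \eqref{c2}.

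It remains to prove \eqref{c3}. If $s=1$, then by \eqref{c1} the set $\Lambda$ can be covered by $o(1/r)$ balls of radius $r$. So $\mathcal{H}^1(\Lambda)=0$.

Let $s<1$. For $x\in\Lambda$ and $r\leq1$, the ball $B(x,r)$ contains a set $f_w(\Lambda)$ with $\|A_w\|\asymp r$. Hence $\nu^K(B(x,r))\geq cr^s$. Now fix a word $u$; the constants below do not depend on it. For small $r$, by \eqref{evol} and $\mathfrak{m}>0$, the set $f_u(\Lambda)$ contains at least $c\mu[u]r^{-s}$ points $z$ whose balls $B(z,2r)$ are disjoint. For small $r$ these balls do not meet $\Lambda\setminus f_u(\Lambda)$, so at least half of them have measure at most $Cr^s$. Each of the corresponding balls $B(z,r)$ has measure at least $cr^s$. Therefore
$$
\nu^K\{x\in f_u(\Lambda):\nu^K(B(x,r))\leq Cr^s\}\geq c\mu[u]\quad\text{for all small }r.
$$
It follows that the set of $x$ with $\liminf_{r\to0}r^{-s}\nu^K(B(x,r))\leq C$ has relative measure at least $c$ in every $f_u(\Lambda)$. By martingale convergence it has full measure.

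Thus the lower $s$-density of $\nu^K$ is at least $c$ at every point of $\Lambda$, and at most $C$ at almost every point. The density theorem for packing measure \cite[Proposition~2.2]{Fb} turns the first bound into $\mathcal{P}^s|_\Lambda\leq C\nu^K$ and the second into $\mathcal{P}^s|_\Lambda\geq c\nu^K$.
\end{proof}

\end{document}
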